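\documentclass{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newcommand{\bC}{\mathbb C}\newcommand{\bR}{\mathbb R}\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}\newcommand{\bP}{\mathbb P}\newcommand{\bL}{\mathbb L}
\newcommand{\bH}{\mathbb H}\newcommand{\cC}{\mathcal C}\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}\newcommand{\cO}{\mathcal O}\newcommand{\cR}{\mathcal R}
\newcommand{\cF}{\mathcal F}\newcommand{\sK}{\mathsf K}\newcommand{\sE}{\mathsf E}
\newcommand{\fh}{\mathfrak h}\newcommand{\e}{\varepsilon}\newcommand{\p}{\partial}
\newcommand{\Pic}{\operatorname{Pic}}\newcommand{\NS}{\operatorname{NS}}
\newcommand{\Frac}{\operatorname{Frac}}\newcommand{\Var}{\mathrm{Var}}

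\title[Cubics with isomorphic Fano varieties]{Cubic fourfolds with isomorphic Fano varieties of lines that are not L-equivalent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For infinitely many $d$, the very general cubic fourfold of discriminant $d$ shares its Fano variety of lines with a second cubic to which it is neither L-equivalent nor birational. We also find arbitrarily large sets of Fourier--Mukai partners, no two of which are L-equivalent or birational. The obstruction is a divisor class on a Shimura curve, extracted from the Gromov--Witten invariants of a family.
\end{abstract}
\maketitle

\section{Introduction}

Let $X$ and $X'$ be smooth complex cubic fourfolds, with Fano varieties of lines $F$ and $F'$ and Kuznetsov components $\cA_X$ and $\cA_{X'}$. Brooke, Frei and Marquand \cite{BFM} compare the first four of the following relations.
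\begin{enumerate}
\item[(\textbf{BE})] $X$ and $X'$ are birational.
\item[(\textbf{FM})] $\cA_X\simeq\cA_{X'}$.
\item[(\textbf{BF})] $F$ and $F'$ are birational.
\item[(\textbf{DF})] $D^b(F)\simeq D^b(F')$.
\item[(\textbf{LE})] $X$ and $X'$ are L-equivalent \cite{KuSh}, that is, $\bL^k([X]-[X'])=0$ in $K_0(\Var_\bC)$ for some $k$, where $\bL=[\mathbb A^1]$.
\end{enumerate}
They give three families of non-isomorphic pairs satisfying (\textbf{BE}), (\textbf{FM}) and (\textbf{BF}), and conjecture that (\textbf{BF}) implies (\textbf{BE}). Huybrechts had conjectured that (\textbf{FM}) implies (\textbf{BE}) \cite[Conjecture 7.3.21]{HuyBook}. Only in one of the three families, the Hassett divisor $\cC_{20}$, is $F$ isomorphic to $F'$. There one even has $[X]=[X']$, because the two cubics have a common blow-up along Veronese surfaces \cite{FL}. The Galkin--Shinder relation $[X^{[2]}]=[\bP^4][X]+\bL^2[F]$ \cite{GS} also invites the question of whether $F$ determines $X$ up to L-equivalence.

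It is now known that (\textbf{FM}) and (\textbf{DF}) are equivalent \cite{KeSe,GZ}, so (\textbf{BF}) implies (\textbf{FM}). More birational partners appear in \cite{BM,JMM}, and the implication from (\textbf{LE}) to (\textbf{FM}) is studied in \cite{BL,MM}. Meanwhile quantum cohomology has produced irrational cubics \cite{KKPY,Gue}, including some with an associated K3 surface \cite{OAI}. We prove that the converse implication, from (\textbf{FM}) to (\textbf{LE}), fails even when the Fano varieties are isomorphic.

\begin{theorem}\label{main}
For infinitely many $d$, the very general $X\in\cC_d$ has a partner $X'\in\cC_d$ such that
\begin{enumerate}
\item[(\textbf{BF})] $F\cong F'$,
\item[(\textbf{FM})] $\cA_X\simeq\cA_{X'}$,
\item[$\neg$(\textbf{LE})] $X$ and $X'$ are not L-equivalent, and
\item[$\neg$(\textbf{BE})] $X$ and $X'$ are not birational.
\end{enumerate}
\end{theorem}

So both conjectures are false, and they stay false if birationality is replaced by L-equivalence.

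\begin{theorem}\label{many}
For every $k$ there is a $d$ such that the very general $X\in\cC_d$ has $k$ Fourier--Mukai partners, no two of which are L-equivalent or birational.
\end{theorem}

Both negative assertions come from one statement. Let $\mathcal J\subset K_0(\Var_\bC)$ be the subgroup generated by the ideal $(\bL-1)$ and the classes of varieties of dimension at most $2$. Call $X$ and $X'$ \emph{separated} if $[X]-[X']\notin\mathcal J$. Separated fourfolds are not L-equivalent, and by weak factorization \cite{AKMW} they are not birational. We show that our pairs are separated. The proof does not make $d$ explicit, does not cover every large $d$, and says nothing about stable birationality.

Our pairs have Hodge isometric transcendental lattices, and an L-equivalence may pass through varieties of any dimension. We therefore need an invariant of all varieties that is finer than the Hodge structure. The idea of following summands of the quantum connection through Iritani's blow-up formula is due to Katzarkov, Kontsevich, Pantev and Yu \cite{KKPY}. We apply it to total spaces of families, where a summand of K3 type carries a cubic differential. For our families this differential is a modular form on a Shimura curve of positive genus, and $X$ and $X'$ sit at different points of the curve. The modularity of derivatives of the prepotential of a K3 fibration, and the theta lift behind it, come from physics \cite{AFGNT,HM}; see also the introduction of \cite{Ob}.

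\subsection*{Outline}
Section~\ref{prelim} collects known results. Section~\ref{tensors} treats the differential invariants, from which Section~\ref{motivic} builds the obstruction. We compute it for K3 surfaces in Section~\ref{k3} and transfer the answer to cubics in Section~\ref{pfaff}. Section~\ref{final} proves the theorems.

\section{Preliminaries}\label{prelim}

\subsection{Periods and Fano varieties of lines}\label{periods}
The moduli space of smooth cubic fourfolds is the complement of the divisors of discriminant $2$ and $6$ in an arithmetic quotient, and it carries a universal family after adding a level structure \cite[Chapters 3 and 6]{HuyBook}. The Pl\"ucker class $g\in H^2(F,\bZ)$ has $g^2=6$, and $g^\perp\cong H^4(X,\bZ)_{prim}(-1)$ \cite{BD}.

If $\NS(F)$ represents neither $-2$ nor $-10$, its ample cone is the whole positive cone \cite[Section 2.2]{BFM}. By the Torelli theorem \cite[Theorem 1.3, Lemma 9.2]{Mar}, a Hodge isometry $H^2(F,\bZ)\cong H^2(F',\bZ)$ then implies $F\cong F'$. In turn $F\cong F'$ implies (\textbf{FM}) \cite[Corollary 1.2]{GZ}. So does a Hodge isometry of Mukai lattices \cite[Theorem 1.1 and the remark after it]{GZ}.

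\subsection{Pfaffian cubics}
Outside finitely many Noether--Lefschetz divisors, a K3 surface $(S,L)$ of degree $14$ is uniquely a transverse section of $\mathrm{Gr}(2,6)$ by a six-dimensional space $W$ of skew forms (Mukai; see \cite{GLT}). The Pfaffian cubic $X\subset\bP(W)$ is smooth unless $W$ contains a form of rank two. Such a form makes the dual tautological bundle, which has $c_1=L$ and $c_2=5$, an extension of globally generated line bundles. This again happens only on finitely many Noether--Lefschetz divisors.

Let $\mathcal K^\circ$ be the complement of all these divisors in the moduli stack. Over it, $H^2(S,\bZ)_{prim}(-1)$ is the orthogonal complement of a flat class $a_1\in H^4(X,\bZ)_{prim}$ with $a_1^2=42$ \cite{BD}. Over any field of definition of $W$,
\begin{equation}\label{relation}
(1+\bL)[X]=[\bP^5]+\bL(1+\bL)[S].
\end{equation}
Indeed, $\{(\omega,v)\in X\times\bP^5:v\in\ker\omega\}$ is a $\bP^1$-bundle over $X$. Its fibre over $v$ is $\bP^j$ exactly when the lines through $v$ parametrized by $S$ form a $\bP^{j-1}$.

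\subsection{Quantum connections}
For a smooth projective $Y$, let $\phi_0=1,\phi_1,\dots$ be a homogeneous basis of $H(Y)=H^{\mathrm{even}}(Y,\bC)$, and put $\tau=\sum\tau^i\phi_i$. Let $R_Y$ be the ring spanned by the homogeneous series $\sum c_{\beta,I}Q^\beta\tau^I$ that are polynomial in $\tau^0$. Here $\beta$ runs over effective curve classes modulo torsion, $\deg Q^\beta=c_1(Y)\cdot\beta$, and $\deg\tau^i=1-\frac12\deg\phi_i$. The coordinates on $H^2$ are omitted, since they enter only through $Q^\beta e^{\tau\cdot\beta}$. Accordingly $\p_iQ^\beta=(\phi_i\cdot\beta)Q^\beta$ if $\phi_i\in H^2$, and $\p_i=\p/\p\tau^i$ otherwise.

The big quantum product $\star$ is defined over $R_Y$. It gives the flat connection
\[
\nabla_i=\p_i+z^{-1}\phi_i\star,\qquad \nabla_z=z\p_z-z^{-1}E\star{}+\tfrac12(\deg-\dim Y),
\]
where $E=c_1(Y)+\sum(\deg\tau^i)\tau^i\phi_i$.

\begin{theorem}[{\cite[Theorem 5.18]{Iri}, \cite[Theorem 5.1]{IK}}]\label{iritani}
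Let $\widetilde Y\to Y$ be either the blow-up of a smooth $Z$ of codimension $c\ge2$, or the projectivization of a vector bundle of rank $c\geq 2$. Let $(Y_1,\dots,Y_c)$ be $(Y,Z,\dots,Z)$ or $(Y,\dots,Y)$ respectively. For a suitable $s$, let $\cR=\bC[q^{\pm1/s}][[Q,\tilde\tau]]$, completed in the graded sense, where $\deg q>0$, $Q$ is the Novikov variable of $Y$, and $\tilde\tau\in H(\widetilde Y)$. Then there are
\begin{enumerate}
\item degree-preserving substitutions $Q^\beta\mapsto Q^{\beta_*}q^{n(\beta)}$ for $\widetilde Y$ and the $Y_j$, injective for $\widetilde Y$, with $\beta_*$ the image of $\beta$ in $Y$ and $n$ linear;
\item a homogeneous change of variables $\tilde\tau\mapsto(\varsigma_j)\in\bigoplus H(Y_j)\otimes\cR$ with invertible Jacobian;
\item an isomorphism $H(\widetilde Y)\otimes\cR[[z]]\cong\bigoplus H(Y_j)\otimes\cR[[z]]$ identifying the connection of $\widetilde Y$ with the sum of the pullbacks by $\varsigma_j$ of those of the $Y_j$. This includes the operators $\xi Q\p_Q+z^{-1}\xi\star$ for $\xi\in H^2(Y)$.
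\end{enumerate}
\end{theorem}

We may restrict to even cohomology because the constructions preserve parity; see \cite[Section 2]{IriNotes}.

\subsection{Specialization}
A \emph{weight} on a ring $R$ of series as above is a real linear function of the exponents. It is \emph{admissible} if each element of $R$ has finitely many terms below any given weight. For instance, give $Q^\beta$ the weight $\omega\cdot\beta$ and each $\tau^i$ the weight $\eta$. This weight $(\omega,\eta)$ is admissible on $R_Y$ when $\omega$ is ample and $\eta\ge0$.

Let $f=(f_0:\dots:f_N)$, with $f_i\in R$, be a point of a projective variety containing no rational curves. The terms of lowest weight in the vector $(f_i)$ define a rational map from a torus to that variety. They are therefore a polynomial times a constant vector, which represents a $\bC$-point $\mathrm{sp}(f)$.

\begin{lemma}\label{sp}
The point $\mathrm{sp}(f)$ does not depend on the admissible weight.
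\end{lemma}
\begin{proof}
The segment between two admissible weights consists of admissible weights, and only finitely many terms can be lowest somewhere on it. So for $w'$ near $w$, the lowest terms for $w'$ are among those for $w$. Hence $\mathrm{sp}(f)$ is locally constant on the segment.
\end{proof}

\section{Automorphic tensors}\label{tensors}

Let $r\in\{1,2\}$ and $G=\mathrm{Aut}((\bP^1)^r)$. We view $(\bP^1)^r$ as a quadric via $(1,t,t^2)$ or $(1,t_1,t_2,t_1t_2)$. Adding $\e\Psi(t)$ to the last coordinate, with $\e^2=0$, deforms the quadric. Put
\[
\Theta(\Psi)=\Psi^{(5)}dt^3\quad(r=1),\qquad
\Theta(\Psi)=\Big(\p_1^3\Psi\,\frac{dt_1^2}{dt_2},\ \p_2^3\Psi\,\frac{dt_2^2}{dt_1}\Big)\quad(r=2).
\]
Under $G$ the function $\Psi$ transforms like a coefficient of $dt^{-2}$ or $(dt_1dt_2)^{-1}$, and $\Theta$ is equivariant by Bol's identity. The kernel of $\Theta$ consists of the restrictions of quadratic forms, and a projective transformation that is trivial modulo $\e$ changes $\Psi$ by such a form. So $\Theta(\Psi)$ is a projective invariant of the deformed quadric. It linearizes the classical invariants of Laguerre--Forsyth and Fubini.

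An \emph{$r$-tensor} is an expression $f_1\,dt^3$ or $(f_1\,dt_1^2/dt_2,\ f_2\,dt_2^2/dt_1)$ with all $f_i\ne0$. Over a field $\sE$ with commuting derivations, we require that $t_i,f_i\in\sE$, that the $dt_i$ be independent, and that the $df_i$ lie in their span. Then all partial derivatives with respect to $t$ are defined, so the tensor has a Taylor series at $t$.

An element of $G(\overline\sE)$ moves $t$ to $0$ and arranges $f_i(0)=1$ and $\p_if_i(0)=0$. The resulting series is unique up to a fixed finite group. The values on its coefficients of the polynomials invariant under this group are the \emph{invariants} of the tensor. They lie in $\sE$. Two tensors have the same invariants if and only if an element of $G(\overline\sE)$ identifies their Taylor series.

\begin{definition}
Let $N$ be a rational quadratic space of signature $(2,r)$. Assume it is anisotropic if $r=1$, and isotropic with nonsquare determinant if $r=2$. Its period domain is $\bH^r\subset(\bP^1)^r\subset\bP(N_\bC)$. A \emph{model} $(N,\Theta)$ is a meromorphic $r$-tensor $\Theta$ on $\bH^r$ that is invariant under an arithmetic subgroup $\Gamma$ of $\mathrm{SO}(N)$. A tensor is \emph{of type} $(N,\Theta)$ if its invariants satisfy exactly the same polynomial relations over $\bC$ as those of $\Theta$.
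\end{definition}

We take $\Gamma$ neat. Then $M=\Gamma\backslash\bH^r$ is a compact curve or a Hilbert modular surface, so meromorphic functions and tensors on $M$ are rational. The invariants of $\Theta$ generate a subfield $\mathfrak F\subset\bC(M)$. A tensor of type $(N,\Theta)$ over $\sE$ gives an embedding $\mathfrak F\to\sE$.

\begin{lemma}\label{rigid}
Let $(N,\Theta)$ and $(N',\Theta')$ be models with the same $r$.
\begin{enumerate}
\item No nonzero element of $\operatorname{Lie}G$ annihilates $\Theta$, and $\bC(M)$ is finite over $\mathfrak F$.
\item If $\gamma\in G(\bC)$ and $\gamma^*\Theta'=\Theta$ on a nonempty open set, then $\gamma$ is induced by a rational similitude $N\to N'$.
\item If $r=1$, the symmetry group $\Gamma_\Theta$ of $\Theta$ contains $\Gamma$ with finite index, and $\mathfrak F$ is the function field of $C=\Gamma_\Theta\backslash\bH$.
\end{enumerate}
\end{lemma}
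\begin{proof}
(1) The annihilator is normalized by $\Gamma$, so it is an ideal of $\mathfrak{sl}_2^r$ by Borel density. If it contained the $i$th factor, invariance under $\p_i$ and $t_i\p_i$ would force $f_i=0$. If $\mathfrak F$ had transcendence degree less than $r$, the normalized Taylor series would be constant along some arc. The normalizing transformations would then give a nonconstant family of local symmetries, and hence a nonzero element of the annihilator.

(2) The graph of $\gamma$ lies over the locus in $M\times M'$ where the invariants agree. By (1), it covers an open piece of an $r$-dimensional algebraic component that is generically finite over $M$. Analytic continuation along loops in this component gives $\gamma\Gamma_1\gamma^{-1}\subset\Gamma'$ for some $\Gamma_1\subset\Gamma$ of finite index. By Borel density $\Gamma_1$ has trivial centralizer in $G$. So $\gamma\in\bP(\mathrm{Hom}(N,N')_\bC)$ is fixed by $\mathrm{Aut}(\bC)$.

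(3) By (2), local symmetries are real, so they preserve $\bH$, and they form a countable group. Two general points have the same invariants exactly when they lie in one orbit. The index is therefore $[\bC(M):\mathfrak F]$.
\end{proof}

Let $\fh$ be the field of Hahn series in $x_1,\dots,x_m$, with rational exponents ordered by an injective weight. It is algebraically closed. Equip it with derivations having the same span as the $x_i\p/\p x_i$. The field $\fh'=\fh(\log x_1,\dots,\log x_m)$ has constants $\bC$, and no nonzero $\bC$-linear combination of the $\log x_i$ lies in $\fh$.

\begin{lemma}\label{lift}
Let $\Theta'$ be a tensor of type $(N,\Theta)$ over an extension $\sE$ of $\fh'$, with coordinates $t_i\in\fh'$ and invariants in $\fh$. If $r=2$, assume $t_i\in\fh$. Then there is a $\gamma\in G(\bC)$ such that $\gamma t\in\fh^r$ is a point of $\bH^r$ plus terms of positive weight, and $\Theta'=\gamma^*\Theta$.
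\end{lemma}
\begin{proof}
Extend $\mathfrak F\to\fh$ to $\bC(M)$. This generic $\fh$-point of $M$ has a centre on a smooth toroidal compactification. Substitute it into local expansions at the centre. We obtain values $\tilde t_i\in\fh'$ of the coordinates of $\bH^r$. We also obtain values of all derivatives of $\Theta$, whose poles lie on an algebraic divisor. These values obey the chain rule.

If the centre is in $M$, then $\tilde t$ is a point of $\bH^r$ plus terms of positive weight. Otherwise $r=2$. In that case $2\pi i\,\tilde t_1$ is, up to a holomorphic term, a positive combination of the logarithms of local equations of the boundary, so $\tilde t_1\notin\fh$.

The invariants agree, so some $\gamma\in G(\overline\sE)$ has $\gamma t=\tilde t$ and identifies the Taylor series. These lie in $\overline\sE[[s-t]]$ and $\overline\sE[[s-\tilde t]]$, where $s$ is the coordinate on $(\bP^1)^r$. Extend a derivation $\p$ by $\p s=0$. By the chain rule it kills both series. So $(\p\gamma)\gamma^{-1}$ annihilates the Taylor series of $\Theta$ at $\tilde t$. By Lemma~\ref{rigid}(1), this linear condition has only the zero solution at a generic point of $M$. Thus $\gamma$ is constant.

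Elements of $\fh'$ that are linearly dependent over the constants of $\overline\sE$ are dependent over $\bC$. Applied to $1,t_i,\tilde t_j,t_i\tilde t_j$, this gives $\gamma\in G(\bC)$. For $r=2$ it follows that $\tilde t_1\in\fh$, so the centre is in $M$.
\end{proof}

\section{A motivic invariant}\label{motivic}

Fix a smooth connected projective variety $P$ of dimension $n$, and a nonzero real combination $b\in H_2(P,\bR)$ of curve classes. By hard Lefschetz its Poincar\'e dual, also written $b$, is a polynomial in divisor classes. Choose a real divisor class $\e$ with $b\cdot\e=1$.

\subsection{Blocks}
Let $Y\to P$ be a morphism from a smooth connected projective variety. From now on we set $Q^\beta=0$ unless $\beta$ is contracted in $P$, and we add the scalar $n/2$ to $\nabla_z$. By the divisor equation, quantum multiplication by $b$ or $\e$ is the cup product. Hence
\[
V_Y=H(Y)/\operatorname{Ann}(b)
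\]
inherits the grading, the product and the connection. It has the perfect pairing $\int bxy$, and $\e^2=0$ on it. The quotient $I_Y=V_Y/\ker\e$ is the image of $H(Y)$ in the cohomology of a general fibre, with the quantum product of that fibre. It is zero if $Y$ does not dominate $P$.

Let $\sK$ be the algebraic closure of $\Frac R_Y$. The generalized eigenspaces of $E\star$ lift uniquely to a decomposition $V_Y\otimes\sK[[z]]=\bigoplus_uV_u$ compatible with $\nabla$. We call the $V_u$ \emph{blocks}. On $V_u$ we replace $\nabla$ by $\nabla-d(u/z)$, and let $\cH\subset V_u[z^{-1}]$ be the generalized kernel of $\nabla_z$. It is preserved by the $\nabla_i$. It is a module over $\sK[\e]/(\e^2)$, written $\sK[\e]$, with $\e$ acting as multiplication by $\e/z$.

\begin{definition}\label{type}
The block $V_u$ is an \emph{$r$-block} if the following hold.
\begin{enumerate}
\item $V_u[z^{-1}]=\cH((z))$, and $\cH$ is free of rank $r+2$ over $\sK[\e]$.
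\item $V_u\subset z^{-1}\cH[[z]]$, and the coefficients of $z^{-1}$ form a line $\sK\Omega$.
\item Over some differential extension $\sE$ of $\sK$, in some horizontal $\sE[\e]$-basis, $\Omega$ is a unit multiple of $(1,y,y^2+\e\Psi)$ or $(1,y_1,y_2,y_1y_2+\e\Psi)$. Here $t_i=y_i\bmod\e$ have independent differentials, $d\Psi$ lies in their span, and $\Theta(\Psi)$ is an $r$-tensor.
\end{enumerate}
The block is \emph{of type} $(N,\Theta)$ if $\Theta(\Psi)$ is.
\end{definition}

Two choices in (3) can be compared over $\Frac(\sE_1\otimes_\sK\sE_2)$. There the bases differ by a constant matrix whose reduction preserves the quadric, so they give the same invariants. Taking $\sE_1=\sE_2$ shows that the invariants lie in $\sK$. The same comparison shows that these notions do not change when we extend $\sK$, adjoin derivations that act trivially, or change the basis of derivations.

\begin{lemma}\label{flat}
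Let $\dim Y=n+2$, and let $V$ be $V_Y$ or $I_Y$. Suppose that $\star$ on $V$ preserves degrees, depends only on $Q$, and is classical when a factor has degree at least $4$. Then $V$ is a single block, $V((z))=\cH((z))$, and Definition~\ref{type}(2) holds. Moreover $(\cH,\Omega)\cong(V\otimes\sK,1)$, with $\nabla_i=\p_i+\phi_i\star$ for $\phi_i\in H^2$ and $\nabla_i=\p_i$ otherwise.
\end{lemma}
\begin{proof}
The only eigenvalue is $\tau^0$. Let $\tau'$ be the part of $\tau$ of degree at least $4$. Conjugation by $e^{-\tau'/z}$ removes $\tau'$ from the connection. The grading operator is $k-1$ on $V^{2k}$, so $\cH=e^{-\tau'/z}\bigoplus_kz^{1-k}V^{2k}\otimes\sK$. With respect to $\cH[[z]]$, the classes in $V^{2k}$ have order $k-1$, and multiplication by $\tau'/z$ raises the order. The claims follow.
\end{proof}

\subsection{Additivity}
Fix a model $(N,\Theta)$, and let $\nu(Y)$ be the number of blocks of that type. If $r=1$, each such block gives a point of $C(\sK)$ by Lemma~\ref{rigid}(3). The sum of these points is Galois invariant, so it defines a point of $\Pic^{\nu(Y)}(C)$ over $\Frac R_Y$. Let $\mu(Y)\in\Pic(C)$ be its specialization.

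\begin{theorem}\label{measure}
The values $\nu(Y)$ and $\mu(Y)$ depend only on the generic fibre of $Y\to P$. They define additive maps on $K_0(\Var_{\bC(P)})/(\bL-1)$. Both vanish on a point and on smooth projective geometrically connected curves. The map $\mu$ also vanishes on such surfaces with nef canonical class.
\end{theorem}
\begin{proof}
In the setting of Theorem~\ref{iritani}, with $Y$ mapping to $P$, we claim that
\begin{equation}\label{add}
\nu(\widetilde Y)=\sum\nu(Y_j),\qquad\mu(\widetilde Y)=\sum\mu(Y_j).
\end{equation}
Set the non-contracted $Q^\beta$ to zero in $\cR$. For a divisor class $\xi$ from $P$, the operator $\xi Q\p_Q+z^{-1}\xi\star$ becomes cup product with $\xi/z$. So the isomorphism commutes with $b$ and $\e$, and it identifies $V_{\widetilde Y}$ with $\bigoplus V_{Y_j}$ over $\cR[[z]]$.

Let $\omega$ be an integral ample class on $Y$. The lowest part of a nonzero element of $R_{Y_j}$ for the weight $(\omega,0)$ is a finite sum $\sum Q^\beta p_\beta(\tau)$ with $p_\beta$ polynomials. The corresponding part of its image in $\cR$ is
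\[
\sum Q^{\beta_*}q^{n(\beta)}e^{\varsigma\cdot\beta}p_\beta(\varsigma),\qquad\varsigma=\varsigma_j|_{Q=0}.
\]
This is nonzero, since up to translation the components of $\varsigma$ are independent formal variables. Thus $R_{Y_j}$ embeds in $\cR$, as does $R_{\widetilde Y}$. Eigenvalues from different summands are distinct, because only those of $Y_j$ depend on the $H^0$-component of $\varsigma_j$. So the blocks of $\widetilde Y$ are those of the $Y_j$. This proves the first equality, and the second before specialization.

Now specialize along the valuation of $\cR$ given by $(\omega,\eta)$, with $\eta>0$ small and $q$ of weight zero. For small $\eta$ the lowest terms of a given vector lie in its lowest part for $(\omega,0)$. By the computation just made, the class for $Y_j$ specializes to $\mu(Y_j)$. On $R_{\widetilde Y}$ the valuation is the weight $(\omega,\eta)$. This weight is admissible although $\omega$ is only nef on $\widetilde Y$: a bound on it leaves finitely many $\beta_*$ and $\tau^I$, and homogeneity then determines $n(\beta)$. By Lemma~\ref{sp}, the class for $\widetilde Y$ specializes to $\mu(\widetilde Y)$. This proves \eqref{add}.

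An $r$-block has image of rank $r+2$ in $I_Y$. So there are no such blocks when $Y$ does not dominate $P$, or when its general fibre is a point or a connected curve. Weak factorization and \eqref{add} now show that only the generic fibre matters. Bittner's presentation \cite{Bit} and \eqref{add} give additive maps on $K_0$, and the case $Y\times\bP^1$ shows that they kill $(\bL-1)$.

Finally, let the general fibre be a connected surface with nef canonical class. Its quantum product is classical for dimension reasons, so Lemma~\ref{flat} applies to $I_Y$. If there is a $1$-block, then $I_Y$ has rank three and is spanned by the powers of a polarization $L$. In a horizontal basis, $\Omega\bmod\e$ is $e^{tL}$, where $t$ is a nonzero multiple of some $\log Q^\beta$. Embed $\sK$ in a Hahn field $\fh$ by an injective admissible weight. If the block had type $(N,\Theta)$, Lemma~\ref{lift} would give $t\in\fh$, which is false.
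\end{proof}

\subsection{Smooth families}
Suppose that $Y$ is smooth over a dense open $P^\circ\subset P$, with connected fibres having no odd cohomology. We call $b$ a \emph{test class} if it is the image of a chosen class in $H_2(P^\circ,\bR)$. A combination of curves orthogonal to all boundary divisors has such a lift, because those divisors span the kernel of $H^2(P)\to H^2(P^\circ)$.

\begin{lemma}\label{free}
Let $b$ be a test class. Let $e_i\in H(Y)$ be homogeneous classes restricting to a basis of the monodromy invariants $I_Y$. Then the $e_i$ form a $\bC[\e]$-basis of $V_Y$.
\end{lemma}
\begin{proof}
The pairing on $I_Y$ is nondegenerate, so the Gram matrix of the $e_i$ and $\e e_i$ is invertible. A class $x$ orthogonal to all of them vanishes on a fibre. It therefore lies in the second step of the Leray filtration over $P^\circ$. Any class is a combination of the $e_i$ plus a class $y$ in that second step. The product $xy$ lies in the fourth step, so $\int bxy=0$. Thus $x=0$ in $V_Y$.
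\end{proof}

The product on $V_Y$ is thus determined by the Gromov--Witten invariants of the fibre and the numbers
\begin{equation}\label{corr}
\langle b\,e_{i_1},e_{i_2},\dots,e_{i_k}\rangle_\beta.
\end{equation}
For contracted curves of genus zero, the absolute and relative virtual classes agree over $P^\circ$. So \eqref{corr} is the pairing of $b$ with a class in $H^2(P^\circ)$ that is compatible with base change.

A test class lifts to any proper generically finite smooth cover, by pulling back its Poincar\'e dual and dividing by the degree. This does not change $V_Y$, provided that $I_Y$ does not grow. It may alter $c_1(Y)$ by a multiple of $\e$. That changes $\nabla_z$ by a commuting nilpotent operator and has no effect on $\cH$ or $\Omega$.

\section{K3 surfaces of degree $14$}\label{k3}

Let $\ell$ be a large prime, and put $\Lambda=\bZ L\oplus\bZ e=\langle14\rangle\oplus\langle-2\ell\rangle$ and $N=(\Lambda\oplus U)_\bQ$. Let $Z^\circ$ parametrize triples $(S,L,e)$ with $(S,L)\in\mathcal K^\circ$ and $\Lambda$ primitive in $\Pic S$. It is open in the irreducible arithmetic quotient $Z$ attached to the orthogonal complement $T$ of $\Lambda$ in the K3 lattice. The lattice $T$ has signature $(2,18)$ and splits off $U^2$ \cite{Nik}. The involution $\sigma\colon e\mapsto-e$ acts on $Z^\circ$.

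Choose a variety $P^\circ$, finite \'etale over the stack $Z^\circ$ and Galois over $Z^\circ/\sigma$. Let $P$ be an equivariant smooth compactification, and $\mathcal S\to P$ a smooth projective model of the family of K3 surfaces.

\begin{theorem}\label{modular}
For large $\ell$ there is a Galois invariant test class $b$ for which $V_{\mathcal S}$ is a single block, of type $(N,\Theta)$ for a model with $r=2$.
\end{theorem}

\begin{proof}
\emph{Step 1: test classes.} For $\delta\in\Lambda^\vee/\Lambda$ and $0<m\in\delta^2/2+\bZ$, let $H(m,\delta)\subset Z$ be the Heegner divisor. If $b$ is a real functional on $\Pic Z$ killing the Hodge class, then
\[
h_b=\sum\big(b\cdot H(m,\delta)\big)q^m\mathfrak e_\delta
\]
is a cusp form of weight $10$ for the Weil representation of $\Lambda$ \cite{Bor99}. Since $T$ splits off $U^2$, every cusp form with real coefficients arises in this way, by Bruinier's converse theorem \cite[Theorem 5.12]{Bru}.

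The $\sigma$-invariant cusp forms include the products of the theta series of $\langle14\rangle$ with the theta components of Jacobi cusp forms of weight $10$ and index $\ell$. Their dimension therefore grows at least linearly in $\ell$ \cite[Section 9]{EZ}.

On the other hand, $Z\setminus Z^\circ$ is cut out by vectors $v\in(L^\perp)^\vee$ of bounded norm. Write $v=v'+\frac j{2\ell}e$ with $v'\in T^\vee$. Then $j=O(\sqrt\ell)$, so $Z\setminus Z^\circ$ lies in $O(\sqrt\ell)$ divisors $H(m,\delta)$ with $m$ bounded. By Eichler's criterion, a component of such a divisor is determined by the largest $k$ with $v'/k\in T^\vee$ and by the class of $v'/k$. Here $k^2$ divides the integer $28\ell m$, and each $k$ leaves at most $28$ classes. So $Z\setminus Z^\circ$ has $O(\ell^{2/3})$ components.

Let $\mathcal B$ be the space of $\sigma$-invariant functionals killing these components and the Hodge class. The rank of $b\mapsto h_b$ on $\mathcal B$ tends to infinity with $\ell$. We have $H^1(P,\bQ)=0$ by Kazhdan's theorem. Composing with the normalized norm map $\Pic P\to\Pic(Z^\circ)_\bQ$ therefore turns each $b\in\mathcal B$ into a curve class orthogonal to the boundary. We choose its lift to $H_2(P^\circ,\bR)$ to be Galois invariant.

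Write $h_b/\Delta=\sum c(m,\delta)q^m\mathfrak e_\delta$, a form of weight $-2$, and put $c(\beta)=c(\beta^2/2,\beta)$ for $\beta\in\Lambda^\vee$. Over $Z^\circ$ no root is orthogonal to $L$. So $c(\beta)=0$ whenever $\beta\cdot L=0$, including $\beta=0$.

\emph{Step 2: the potential.} Fix lifts of $L$ and $e$ to $\mathcal S$, and put $\kappa(t)=\int b\,t^3$ for $t\in\Lambda_\bC$. Let $n_\beta$ be the unpointed genus zero invariants weighted by $b$. The Gromov--Witten/Noether--Lefschetz relation \cite[Theorem 1]{MP} and the Yau--Zaslow formula for all classes \cite{KMPS} give
\[
\cF(t):=\frac{\kappa(t)}6+\sum n_\beta e^{\beta\cdot t}=\frac{\kappa(t)}6+\sum_{\beta\in\Lambda^\vee,\ \beta\cdot L>0}c(\beta)\operatorname{Li}_3(e^{\beta\cdot t}).
\]
The relation is stated in \cite{MP} for degrees on complete curves. Its proof computes the contribution of each curve class as the reduced invariant times the corresponding Noether--Lefschetz divisor, or times minus the Hodge class. So it is an identity of divisor classes, and we may pair it with $b$.

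As for a Calabi--Yau threefold, the invariants \eqref{corr} with $\beta\neq0$ vanish unless all insertions have degree $2$. So Lemma~\ref{flat} applies to $V_{\mathcal S}$. By Lemma~\ref{free}, this space has a $\bC[\e]$-basis $1,L,e,o$. Here $o$ lifts the point class of a fibre, and we choose it orthogonal to $L$ and $e$. In a horizontal basis, $\Omega$ is a unit multiple of the $J$-function
\[
J=e^t\Big(1+\e\sum n_\beta e^{\beta\cdot t}(\beta-2o)\Big).
\]
Consider the $\bC[\e]$-valued quadratic form $x_0+x_1+x_2o\mapsto x_1\cdot x_1-2x_0x_2$, with the product taken in $\Lambda$. Its value on $J$ is
\[
\e\Big(\kappa-\tfrac13\kappa+4\sum n_\beta e^{\beta\cdot t}\Big)=4\e\cF.
\]
So in real null coordinates, with $t\cdot t=2t_1t_2$, we have $\Psi=-2\cF$.

\emph{Step 3: modularity.} The raising operator sends $h_b/\Delta$ to a form of weight $0$ with coefficients $c(m,\delta)\big(m+\frac1{2\pi s}\big)$, where $s$ is the imaginary part of the modular variable. Let $\Phi$ be its regularized theta lift for $\Lambda\oplus U$. We use three facts from \cite{Bor98}.

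First, $\Phi$ is invariant under an arithmetic group and real analytic away from divisors $\lambda^\perp$. Along these it has logarithmic singularities, with leading coefficient proportional to the sum of $c(\lambda'^2/2,\lambda')\lambda'^2$ over the dual vectors $\lambda'\in\bQ\lambda$ \cite[Theorem 6.2]{Bor98}.

Second, write $t=2\pi i(\mathbf x+i\mathbf y)$, with $\mathbf y$ large and close to the ray of $L$. By \cite[Theorem 7.1]{Bor98},
\begin{multline*}
\Phi=\Phi_0(\mathbf y)+\sqrt2\,|\mathbf y|\sum_{\beta\ne0,\ k>0}c(\beta)e^{2\pi ik\beta\cdot\mathbf x}\\
\times\int_0^\infty\Big(\frac{\beta^2}2+\frac1{2\pi s}\Big)\exp\Big(-\frac{\pi k^2\mathbf y^2}{2s}-\frac{2\pi s(\beta\cdot\mathbf y)^2}{\mathbf y^2}\Big)\frac{ds}{s^{3/2}}.
\end{multline*}

Third, $\Phi_0/|\mathbf y|$ is a polynomial of degree at most $3$ in $\mathbf y/|\mathbf y|$ on each Weyl chamber \cite[Theorem 10.3]{Bor98}. By Step 1, $L$ lies on no wall.

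The vanishing of $\kappa$, and of $\Phi_0$ near $L$, imposes at most $14$ linear conditions on $b$. For large $\ell$ we can choose $b\in\mathcal B$ satisfying them with $h_b\ne0$.

We evaluate the integrals using $\int_0^\infty e^{-A/s-Bs}s^{-3/2}ds=\sqrt{\pi/A}\,e^{-2\sqrt{AB}}$ and its derivative in $A$. With $y_i=\operatorname{Re}t_i$, this gives
\begin{align*}
\Phi&=4\operatorname{Re}\sum_{\beta\cdot L>0,\ k>0}c(\beta)\Big(\frac{\beta^2}{2k}+\frac{1-k\beta\cdot y}{k^3y_1y_2}\Big)e^{k\beta\cdot t}\\
&=4\operatorname{Re}\Big(\p_1-\frac1{y_1}\Big)\Big(\p_2-\frac1{y_2}\Big)\cF.
\end{align*}
Differentiating, we find
\[
\Big(\p_1+\frac1{y_1}\Big)\p_1\,y_2^2\,\overline\p_2\Phi=\p_1^3\cF.
\]
The operator on the left is a product of Maass operators. It takes invariant functions to coefficients of invariant tensors $dt_1^2/dt_2$. The left side is holomorphic near the cusp, hence everywhere off the divisors. It has polynomial growth along them, so it is meromorphic. The same holds with the indices exchanged. Thus $\Theta(\Psi)$ extends to an invariant meromorphic $\Theta$ on $\bH^2$.

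It remains to check that both coefficients are nonzero. Since $\Lambda$ is anisotropic, $\p_i^3\cF=0$ would give $\cF=0$, and so $\Phi=0$. But $h_b/\Delta$ is nonzero of negative weight, so $c(m,\delta)\ne0$ for some $m<0$. Take $m$ minimal. The summand $U$ provides a primitive dual vector $\lambda$ in the class $\delta$ with $\lambda^2=2m$. Then $\Phi$ is singular along $\lambda^\perp$, a contradiction.
\end{proof}

\section{Families of cubics through the Pfaffian locus}\label{pfaff}

Fix $\ell$, $b$ and $(N,\Theta)$ as in Theorem~\ref{modular}. Let $\mathcal X\to P$ be an equivariant model of the family of Pfaffian cubics. Its invariant cohomology is spanned by the powers of the hyperplane class $h$ and by
\[
A=\bQ a_1\oplus\bQ a_2\cong\langle42\rangle\oplus\langle2\ell\rangle,
\]
where $a_2$ corresponds to $e$. We will deform $\mathcal X$ so that only one class $a\in A$ stays algebraic.

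Let $W^\circ$ be a smooth variety carrying a family of smooth cubics. Assume that one class spans the invariant primitive cohomology, also after finite covers. Suppose that a finite \'etale cover of $P^\circ$ maps to $W^\circ$, pulling the family back to $\mathcal X$ and the class back to $a$. Let $P_2^\circ\to W^\circ$ be a proper generically finite smooth cover, with compactification $P_2$, and let $\mathcal Y\to P_2$ be a model of the family. If a test class $b_2$ on $P_2$ has the same image in $H_2(W^\circ,\bR)$ as the lift of $b$, we say that $(\mathcal Y,b_2)$ has \emph{direction} $a$.

\begin{theorem}\label{cubic}
There are an integer $p_0$ and a nonzero power series $\Psi$ on $A_\bC$, with terms only in degrees $5,8,11,\dots$, such that the following holds. Let $a\in A$ be nonzero, and suppose that
\[
\Theta^a=\frac1{a^2}\,\frac{d^5\Psi(va)}{dv^5}\,dv^3
\]
is nonzero.
\begin{enumerate}
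\item Let $(\mathcal Y,b_2)$ have direction $a$, and define $\mu$ using a model $(N',\Theta')$ with $r=1$. If $\Theta^a=\gamma^*\Theta'$ for some $\gamma\in\mathrm{PGL}_2(\bC)$ with $\gamma(0)\in\bH$, then $\mu(\mathcal Y)$ is the class of the image of $\gamma(0)$ in $C$. Otherwise $\mu(\mathcal Y)=0$.
\item Suppose that $a^2$ has odd valuation at a prime $p>p_0$ with $p\equiv2\bmod3$. Then such a $\gamma$ exists for a model $(N_a,\Theta_a)$ with $N_a$ anisotropic over $\bQ_p$, and the curve $C$ of this model has positive genus.
\end{enumerate}
\end{theorem}

We prove this in the next three subsections.

\subsection{The block of $\mathcal X$}
Only multiples of the class of a line contribute to $V=V_{\mathcal X}$, and this class has degree $3$. So we may substitute $Q^\beta=e^{\tau\cdot\beta}$ and work over the ring $\cO$ of formal functions of $\tau\in V$.

At $\tau=0$ and modulo $\e$, we have $E=3h$, $h^{\star5}=27h^{\star2}$ and $h\star A=0$ \cite{Bea}. Hence $V\otimes\cO[[z]]$ splits into a summand $V_0$ of rank $4$ over $\cO[[z]][\e]$ and three summands of rank $1$. After passing to a finite cover, \eqref{relation} and Theorem~\ref{measure} give $\nu(\mathcal X)=\nu(\mathcal S)=1$. The small summands cannot contain a $2$-block. So $V_0$ is generically a single block of type $(N,\Theta)$. Its eigenvalue $u$ is a multiple of a trace and lies in $\cO$.

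We extend its structure over $\tau=0$. The module $V'=V_0[z^{-1}]\cap\cH[[z]]$ lies between $z^kV_0$ and $z^{-k}V_0$ for some $k$. So $V'/zV'$ is a finite $\cO$-module with a flat connection. It therefore equals $B\otimes\cO$, where $B$ is the space of horizontal sections and is free of rank $4$ over $\bC[\e]$. Thus $V'$ is the unique free lattice stable under $\nabla_z$ with nilpotent residue. In particular, its formation commutes with restricting the parameters.

Let $1_0$ be the component of $1$ in $V_0$. The module $V_0/zV_0$ is generated by $1_0$ and the $z\nabla_i1_0$, and the latter lie in $V'$. So we may take $\Omega=z1_0\bmod zV'$.

The monodromy of all cubic fourfolds is Zariski dense in the orthogonal group of the primitive cohomology \cite[Chapter 1]{HuyBook}. Hence everything is $\mathrm O(A_\bC)$-equivariant modulo $\e$, and $B/\e B=\Pi\oplus A_\bC$ with $\Pi$ a trivial representation of rank two. On the slice $\tau\in A_\bC$, equivariance gives
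\[
\Omega\equiv\Omega_\Pi(\tau^2)+f(\tau^2)\,\tau\pmod\e.
\]
At $\tau=0$ and modulo $\e$, the operator $\nabla_z$ acts on $A_\bC[[z]]$ as $z\p_z$. So $A_\bC[[z]]$ is the corresponding isotypic part of $V'$. The component of $z\nabla_a1_0$ in it is $a+O(z)$, whence $f(0)=1$.

The reduction of $\Omega$ lies on a unique quadric, which is smooth and $\mathrm O(A_\bC)$-stable. Its equation at $(x,y)\in\Pi\oplus A_\bC$ is therefore $q_\Pi(x)=y^2$, with $q_\Pi$ nondegenerate. Now $q_\Pi(\Omega_\Pi(s))=f(s)^2s$ vanishes to order exactly one. So $x_0=\Omega_\Pi(0)$ is a nonzero isotropic vector. Choose a suitably scaled second isotropic vector $x_\infty\in\Pi$, and lift the basis to $B$. Up to a unit,
\begin{equation}\label{omega}
\Omega=x_0+y+\big(y^2+\e\Psi\big)x_\infty,\qquad y\in A\otimes\cO[\e].
\end{equation}
Put $t=y\bmod\e$. On the slice, $t=\tau+\cdots$, so $t$ is part of a coordinate system on $\cO$. Since $d\Psi$ lies in the span of $dt$, the function $\Psi$ is a power series in $t\in A_\bC$.

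There are two symmetries of $\Theta(\Psi)$. Since $b$ is Galois invariant, $\sigma$ gives the reflection $a_2\mapsto-a_2$. For the second, let $\zeta=e^{2\pi i/3}$. Multiply $V^{2k}$ by $\zeta^k$, the part of $\tau$ in $V^{2k}$ by $\zeta^{k-1}$, and $z$ by $\zeta^{-1}$. By homogeneity this preserves $\nabla$ and $\e/z$. The induced projective transformation $\chi$ fixes $x_0$, commutes with $\mathrm O(A_\bC)$, and covers $\tau\mapsto\zeta\tau$ on the slice. So $\chi(t)=\zeta t$. After subtracting an element of the kernel of $\Theta$, we conclude that $\Psi$ has terms only in degrees $5,8,11,\dots$.

\subsection{Proof of Theorem~\ref{cubic}(1)}
Let $e_i$ be lifts of $1,h,\dots,h^4,a$ to a smooth compactification of the family over $W^\circ$, and pull them back to $\mathcal X$ and $\mathcal Y$. Let $a^\perp\in A$ be a nonzero vector orthogonal to $a$. Restrict $\tau$ to the $\bC[\e]$-span of the $e_i$.

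Modulo $\e$, the reflection in $a^\perp$ fixes $\tau$ and preserves the product. Hence the elements of $V$ whose reduction is orthogonal to $a^\perp$ form a subalgebra, in which $\e a^\perp$ spans an ideal. The quotient is free on the $e_i$, and its product is determined by the numbers \eqref{corr}. These numbers agree for $\mathcal X$ and $\mathcal Y$, because $b$ and $b_2$ have the same image in $H_2(W^\circ,\bR)$. So this subquotient is $V_{\mathcal Y}$.

On the restricted parameter space we have $t=va$, where $v$ is a coordinate vanishing at $\tau=0$. In the subquotient, \eqref{omega} becomes $(1,\tilde v,\tilde v^2+\e\Psi(va)/a^2)$ with $\tilde v\equiv v\bmod\e$. Thus $\mathcal Y$ has exactly one $1$-block, and its tensor is $\Theta^a$. By Lemma~\ref{lift}, this block has type $(N',\Theta')$ exactly when $\gamma$ exists.

In that case its point of $C$ is the image of $\gamma(v)$. This is an $\cO$-point centred at the image of $\gamma(0)$. It is defined over the fraction field of the subring of $R_{\mathcal Y}$ involving only multiples of the line class. On that subring the weight $(0,1)$ is admissible, by homogeneity. Specializing an $\cO$-point along this weight sets all coordinates outside $H^2$ to zero. The result is constant, so it equals the centre. Lemma~\ref{sp} finishes the proof.\qed

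\subsection{Proof of Theorem~\ref{cubic}(2)}
Embed $\bC[[t]]$ in a Hahn field, giving the two variables positive weights. By Lemma~\ref{lift}, $\Theta(\Psi)=\gamma^*\Theta$ for some $\gamma$ with $\gamma(0)\in\bH^2$. Let $\iota\colon\Pi\oplus A_\bC\to N_\bC$ be a similitude inducing $\gamma$. By Lemma~\ref{rigid}(2), it carries $\chi$ and $\sigma$ to rational similitudes of $N$, up to scalars.

The eigenvalues of $\chi$ are proportional to $\zeta^{-1},\zeta$ on $\Pi$ and $1,1$ on $A_\bC$. Hence $\iota A_\bC$ and its orthogonal complement $\iota\Pi$ are defined over $\bQ$. The latter has a rational isometry of order three, so its form is $\langle k_0\rangle\oplus\langle3k_0\rangle$ with $k_0\in\bQ^\times$. It contains the period point $\gamma(0)$, so $k_0>0$.

The reflection $\sigma$ shows that the lines $\bC\iota a_2$ and $\bC\iota a_1$ are rational. Write $\iota a_i=c_ia_i'$ with $a_i'\in N$. Modulo squares,
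\[
a_1'^2\,a_2'^2\equiv3\det N\equiv21\ell\equiv a_1^2a_2^2.
\]
So $(c_1/c_2)^2$ is a rational square. Thus $\iota|_A$ is a complex multiple of a rational similitude, say with multiplier $k_1$. For every nonzero $a\in A$, the space $\iota(\Pi\oplus\bC a)$ is then the complexification of a rational subspace
\[
N_a\cong\langle k_0\rangle\oplus\langle3k_0\rangle\oplus\langle k_1a^2\rangle
\]
of signature $(2,1)$. If $p_0$ is large and $p$ is as in the statement, then $N_a$ is anisotropic over $\bQ_p$.

The map $\gamma$ sends the line $\bC a$ into the conic of $N_a$. Locally, $\Theta$ determines its potential up to a quadratic form. Restricting the potential to the conic therefore gives a well-defined tensor $\Theta_a$ on the period domain of $N_a$, invariant under the stabilizer of $N_a$ in $\Gamma$. In the chart $t$, its coefficient is a linear combination of second derivatives of the coefficients of $\Theta$. These are meromorphic on $\bH^2$ and holomorphic at $\gamma(0)$. So $\Theta_a$ is meromorphic, and $\gamma^*\Theta_a=\Theta^a$.

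By Lemma~\ref{rigid}(3), $C$ is the quotient of $\bH$ by an arithmetic Fuchsian group whose quaternion algebra ramifies at $p$. Only finitely many commensurability classes of arithmetic Fuchsian groups contain a group of genus zero \cite{LMR}. So $C$ has positive genus once $p_0$ is large enough.\qed

\subsection{Dependence on the direction}
There are infinitely many primes $p\equiv-1\bmod15$ modulo which $-21\ell$ is a square, by Dirichlet's theorem. Call such a prime \emph{good} if $p>p_0$. The space $A$ is isotropic over $\bQ_p$ for every good $p$.

\begin{lemma}\label{rho}
There are a finite set $\Sigma\subset\bP(A_\bC)$ and a nonconstant rational function $\rho$ on $\bP(A_\bC)$ with the following property. If $[a],[a']\notin\Sigma$, then $\Theta^a$ and $\Theta^{a'}$ are nonzero. If moreover a M\"obius transformation fixing $0$ identifies them, then $\rho(a)=\rho(a')$.
\end{lemma}
\begin{proof}
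Write $\Theta^a=\sum_{j\ge1}\theta_j(a)v^{3j-3}dv^3$, with $\theta_j$ a rational function homogeneous of degree $3j$. Let $i$ be minimal with $\theta_i\not\equiv0$. Let $\Sigma$ consist of the zeros of $\theta_i$ and the isotropic directions. Pulling back by $v\mapsto\lambda v/(1+\alpha v)$ produces a term $v^{3i-2}$ unless $\alpha=0$. So an identification gives $\theta_j(a')=\lambda^{3j}\theta_j(a)$. Any nonconstant ratio $\theta_j^i/\theta_i^j$ will serve as $\rho$.

Suppose that all these ratios are constant. Near a real direction outside $\Sigma$, rescale $a$ analytically so that $\theta_i(a)=1$. Then every $\theta_j$ is locally constant, so the $\Theta^a$ for an open set of real directions agree up to scaling $v$. By weak approximation, this set contains some $a\in A$ with $a^2$ of odd valuation at a good prime. It also contains some $a'\in A$ with $a'^2$ of odd valuation at a good prime where $N_a$ is isotropic. Then $N_a$ and $N_{a'}$ are not similar, contrary to Lemma~\ref{rigid}(2).
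\end{proof}

\section{Cubics of large discriminant}\label{final}

Let $X_0$ be a very general fibre of $\mathcal X$. Put $\Lambda_0=H^4(X_0,\bZ)_{prim}$, and let $T_0=A^\perp\subset\Lambda_0$ be its transcendental lattice. For nonzero $a\in A$, let $T_a=a^\perp\subset\Lambda_0$. The period domain of $T_a$ dominates a Hassett divisor.

\begin{proposition}\label{criterion}
Let $a,a'\in A$ satisfy $[a],[a']\notin\Sigma$ and $\rho(a)\ne\rho(a')$, and suppose that $a^2$ has odd valuation at a good prime. Let $\psi\colon T_a\to T_{a'}$ be an isometry that is the identity on $T_0$. Then for a very general period $\omega$ of $T_a$, the cubics $X$ and $X'$ with periods $\omega$ and $\psi\omega$ are smooth and separated.
\end{proposition}
\begin{proof}
Take the open set of periods for which both cubics are smooth, and let $W^\circ$ be its quotient by a small congruence subgroup. It carries two families of cubics. On the periods of $\mathcal X$ the two cubics coincide and are smooth. So a finite \'etale cover of $P^\circ$ maps to $W^\circ$. It pulls both families back to $\mathcal X$, and their invariant classes back to $a$ and $a'$.

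Suppose that $[X]-[X']\in\mathcal J$ at a point of $W^\circ$ that is generic over a countable algebraically closed field of definition. An isomorphism of fields $\bC\cong\overline{\bC(W^\circ)}$ carries this point to the geometric generic point. So the relation holds over a finite extension $\bC(P_2)$ of $\bC(W^\circ)$. Modulo $(\bL-1)$, the group $\mathcal J$ is generated by a point, smooth projective curves, and smooth projective surfaces with nef canonical class. Enlarging the field, we may assume that the relation involves only geometrically connected varieties of these kinds.

Push the lift of $b$ forward to $W^\circ$, and lift it to a class $b_2$ on $P_2$. If $b_2$ vanishes in $H_2(P_2,\bR)$, blow up a point of $P_2^\circ$ and add an exceptional line. The two families $\mathcal Y$ and $\mathcal Y'$ over $P_2$ now have directions $a$ and $a'$.

Define $\mu$ using $b_2$ and the model $(N_a,\Theta_a)$. By Theorem~\ref{measure}, $\mu(\mathcal Y)=\mu(\mathcal Y')$. By Theorem~\ref{cubic}, the left side is the class of a point on a curve $C$ of positive genus. The right side is therefore the class of a point too, and the two points are equal. So $\Theta^a$ and $\Theta^{a'}$ are germs of $\Theta_a$ at points in one orbit of its symmetry group. Lemma~\ref{rho} gives $\rho(a)=\rho(a')$, a contradiction.
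\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $D=\NS(F(X_0))$, so that $D_\bQ=\bQ g\oplus A(-1)$. The isometries of $H^2(F(X_0),\bZ)$ of determinant one that fix $T_0$ pointwise form an arithmetic subgroup $\Gamma_0\subset\mathrm{SO}(D)$. For $\varphi\in\Gamma_0$ with $\varphi g\neq\pm g$, let $a$ and $a'$ be the components in $A$ of $\varphi g$ and $\varphi^{-1}g$. Then
\[
a^2=\tfrac16\big((g\cdot\varphi g)^2-36\big),
\]
and $\psi=\varphi^{-1}$ maps $T_a=\langle g,\varphi g\rangle^\perp$ onto $T_{a'}$.

Fix a good prime $p\nmid\det D$. Then $D\otimes\bZ_p=\bZ_pg\oplus(U\otimes\bZ_p)$. It contains a vector of square $6$ of the form $(1+p)g+w$ with $w\in U\otimes\bZ_p$. The spin group over $\bZ_p$ is transitive on vectors of square $6$. This follows from Witt's theorem, since the stabilizer of $g$ realizes both determinants and all unit spinor norms.

By strong approximation, the condition $g\cdot\varphi g\equiv6+6p\bmod p^2$ therefore holds on a coset of a finite index subgroup of $\Gamma_0$. This coset is Zariski dense in $\mathrm{SO}(D_\bC)$ by Borel density. The map $\varphi\mapsto([a],[a'])$ dominates $\bP(A_\bC)^2$, because left and right multiplication by $\mathrm{SO}(A_\bC)$ move $a$ and $a'$ independently. So we can choose $\varphi$ in the coset with $[a],[a']\notin\Sigma$ and $\rho(a)\ne\rho(a')$. The norm $a^2$ has valuation one at $p$.

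Proposition~\ref{criterion} gives separated cubics $X,X'\in\cC_d$, with $X$ very general and $p\mid d$. The map $\varphi^{-1}$ is a Hodge isometry $H^2(F,\bZ)\to H^2(F',\bZ)$. Modulo $p$, the form on $\NS(F)$ is $6x^2$. As $p\equiv-1\bmod15$, neither $-3$ nor $-15$ is a square modulo $p$. So $\NS(F)$ represents neither $-2$ nor $-10$. By Section~\ref{periods}, $F\cong F'$ and $\cA_X\simeq\cA_{X'}$. Letting $p$ grow gives infinitely many $d$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{many}]
Put $A_\bZ=A\cap\Lambda_0$ and $m=3[\Lambda_0:T_0\oplus A_\bZ]$. For primitive $w\in A_\bZ$, let $T(w)$ be the saturation of $T_0\oplus\bZ w$. It equals $T_a$ for $a\perp w$, and $a^2\equiv21\ell w^2$ modulo squares. The gluing of $T_0$ and $\bZ w$ depends only on $w$ modulo $m$. So if $w\equiv w'\bmod m$ and $w^2=w'^2$, then $w\mapsto w'$ extends to an isometry $T(w)\to T(w')$ that is the identity on $T_0$.

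Fix a large good prime $p$. Choose a primitive $w_0\equiv a_2\bmod m$ such that $w_0^2$ has valuation one at $p$. The space $A$ is a line over $\bQ(\sqrt{-21\ell})$, with $(\pi w)^2=\pi\bar\pi\,w^2$. By Chebotarev's theorem, for any $s$ there are prime elements $\pi_1,\dots,\pi_s$ that are congruent to $1$ modulo $m$ times the conductor of $A_\bZ$, and that lie over distinct large split primes. Multiply $w_0$ by one of $\pi_j,\bar\pi_j$ for each $j$. This gives $2^s$ pairwise non-proportional primitive vectors $w\equiv a_2\bmod m$, all of the same norm.

For $s$ large, $\rho$ takes at least $k$ values on those orthogonal directions that lie outside $\Sigma$. Proposition~\ref{criterion} then gives $k$ pairwise separated cubics with Hodge isometric transcendental lattices $T(w)$. Each is very general in the same $\cC_d$.

Since $T(a_2)$ has discriminant $14$, we have $d=7w^2/\ell$, which is prime to $3$. So the discriminant group of $T(w)$ is cyclic \cite[Section 3.2]{Has}. The primitive embedding of $T(w)(-1)$ in the Mukai lattice is then unique up to isometry \cite[Theorem 1.14.4]{Nik}. The $k$ cubics therefore have Hodge isometric Mukai lattices, and they are Fourier--Mukai partners.
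\end{proof}

\end{document}
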